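\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Pq}{\mathsf{P}}
\newcommand{\Eq}{\mathsf{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\wt}{\operatorname{wt}}

\title{Values of random walk intersection exponents\\ on the uniform infinite quadrangulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the intersection exponents of simple random walks on a random
planar lattice, confirming a 1998 prediction of Duplantier from
two-dimensional quantum gravity. Let $L\ge2$ independent walks move on the
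faces of the uniform infinite planar quadrangulation, starting next to each
other. We prove that the probability that their first $t$ steps are disjoint is
$$t^{-(2L-1)/4}$$
up to a power of $\log t$. In the half-plane the probability is exactly
multiplicative in $L$, and the exponent is $L/2$. One consequence is that a
walk of $t$ steps has on average $t^{1/4+o(1)}$ cut times.

The proofs adapt the argument by which Lawler, Schramm and Werner obtained the
Brownian exponents, with the spatial Markov property of the lattice in place of
conformal invariance. No scaling limit is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The probability that $L$ simple random walks in $\mathbb Z^2$, started near each
other, stay disjoint for $t$ steps is $t^{-\zeta_L+o(1)}$, where
$\zeta_L=(4L^2-1)/24$. This value was predicted by Duplantier and Kwon
\cite{DK} and proved by Lawler, Schramm and Werner \cite{LSW2}. Shortly before
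the proof, Duplantier \cite{D} gave a physical derivation in two steps. He first
moved the walks to a random planar lattice, and argued that the bulk and boundary
exponents there are
\begin{equation}\label{dup}
\Delta_L=\frac{2L-1}{4},\qquad \widetilde\Delta_L=L .
\end{equation}
He then returned to the plane by the Knizhnik--Polyakov--Zamolodchikov (KPZ)
formula \cite{KPZ}, which reads $\zeta=\Delta(2\Delta+1)/3$. The proof in
\cite{LSW2} does not pass through a random lattice, and so left (\ref{dup}) open.
The purpose of the present paper is to prove (\ref{dup}).

Let us describe the results. Take the uniform infinite planar quadrangulation
whose root face has degree $2\ell$, and let $\PP^\infty_\ell$ denote its law. For
$\ell=2$ this is the usual uniform infinite planar quadrangulation (UIPQ). Larger
values of $\ell$ only make room for more walks. A \emph{walk} moves from face to
face, each time crossing a uniformly chosen side. It is thus a simple random walk
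on the dual map, which is a random $4$-regular analogue of $\mathbb Z^2$. Let
$X^1,\dots,X^L$ be walks, independent given the map, that start in the root face
and leave it through $L$ prescribed distinct sides. Let $\NN_t$ be the event that
the sets
$$\{X^i_1,\dots,X^i_t\},\qquad i=1,\dots,L,$$
are pairwise disjoint and do not contain the root face. As in the KPZ formula,
probabilities are averaged over both the map and the walks.

\begin{theorem}\label{main1}
For $2\le L\le2\ell$ there are constants $c,C>0$, depending only on $\ell$, such
that for all $t\ge2$,
$$c\,t^{-(2L-1)/4}(\log t)^{-8L-4}\le\PP^\infty_\ell[\NN_t]\le C\,t^{-(2L-1)/4}.$$
The same bounds hold for $L=1$ if we require in addition that the walk has not
separated the root face from infinity by time $t$.
\end{theorem}

Letting $\ell\to\infty$ gives the uniform infinite half-planar quadrangulation
(UIHPQ) \cite{CM}, in which the root face is the outside. We write $\HH$ for its
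law. Let $w(t)$ be the $\HH$-probability that a single walk does not return to
the outside during its first $t$ steps.

\begin{theorem}\label{main2}
For all $L\ge1$, all $t\ge1$ and any $L$ distinct boundary sides,
$$\HH[\NN_t]=w(t)^L .$$
Moreover, $c\,t^{-1/2}(\log t)^{-8}\le w(t)\le C\,t^{-1/2}$ for all $t\ge2$.
\end{theorem}

Boundary exponents refer to boundary length, which at time $t$ is of order
$t^{1/2}$. So Theorem \ref{main2} is the statement $\widetilde\Delta_L=L$; see
also the remarks in Section \ref{s.remarks}. The KPZ formula sends this value to
$L(2L+1)/3$, the Brownian half-plane exponent of \cite{LSW1}.

Call $s\in\{1,\dots,t-1\}$ a \emph{cut time} of $X[0,t]$ if the three sets
$X[0,s-1]$, $\{X_s\}$ and $X[s+1,t]$ are pairwise disjoint. In $\mathbb Z^2$ the
expected number of cut times is $t^{3/8+o(1)}$. On the random lattice we get the
following.

\begin{corollary}\label{cut}
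For the walk started at the root face of the UIPQ and $t\ge 2$, the expected number
of cut times of $X[0,t]$ lies between $c\,t^{1/4}(\log t)^{-20}$ and $C\,t^{1/4}$.
\end{corollary}

The closest earlier work is that of Benjamini and Curien \cite{BC}. They explored
the UIPQ along a random walk and determined how fast its pioneer points move away
from the root. This is a form of the case $L=1$, with graph distance as the clock.
See \cite{CMa} for extensions that include walks on dual maps. Gwynne and Miller
\cite{GM} and Gwynne and Hutchcroft \cite{GH} found the spectral dimension and the
displacement exponent for the uniform infinite triangulation, by comparing it with
a map built from Liouville quantum gravity. The KPZ formula is a theorem in the
continuum \cite{DS}. Recent preprints \cite{O1,O2} show that the walk converges to
Liouville Brownian motion on two other ensembles of maps. We know of no earlier
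computation of an exponent (\ref{dup}) with $L\ge2$ for walks on a uniform random
map.

\medbreak
Our method comes from \cite[Section 6]{LSW2}, which builds on \cite{LW1,LW2}.
There, two independent random sets are placed in one domain, and a
non-intersection probability is computed twice, by conditioning on either set.
This works because Brownian excursions have a restriction property, and because
conformal invariance describes what is left of the domain by one number, an
extremal distance. On a random quadrangulation, walks still have the restriction
property, and what is left of the map is again described by one number, its
perimeter. We use this in two ways. It gives an exact product formula for disjoint
walks, which plays the part of the cascade relations of \cite{LW1} and makes
rigorous the factorization underlying \cite{D}. It also lets us evaluate in two
ways the chance that an excursion is hit by an independent walk. Comparing the two
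answers bounds the one quantity that the product formula leaves unknown.

The product formula is derived in Section \ref{s.prelim}. Section \ref{s.one}
contains the upper bounds for one walk. In Section \ref{s.res} we show by planar
duality that these upper bounds control effective resistances, and we deduce the
matching lower bound. The pieces are assembled in Section \ref{s.proof}.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation}

The letters $c$ and $C$ denote positive constants that may change from line to
line. They are absolute, except in Theorem \ref{main1} and its proof, where they may
depend on $\ell$. We write $a\asymp b$ if $c\le a/b\le C$. For a function $f$ on the
vertices of a finite graph, $\en(f)$ is the sum of $|f(y)-f(y')|^2$ over all edges
$yy'$. Standard facts on electrical networks can be found in
\cite[Chapters 2 and 9]{LP}.

\subsection{Quadrangulations with a boundary}

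A \emph{quadrangulation of half-perimeter $\ell\ge1$} is a planar map with a root
face of degree $2\ell$, whose sides are numbered cyclically, and whose other faces,
the \emph{squares}, have degree $4$. We view it as a way of gluing the sides of
these polygons in pairs to form a sphere. Two sides of the same polygon may be glued
together, so the boundary need not be simple. Such a map is bipartite. The only
quadrangulation of half-perimeter $0$ is a single vertex. We write $|\m|$ for the
number of squares of $\m$.

Put $b_\ell=4^{-\ell}\binom{2\ell}{\ell}$. The number $N(\ell,n)$ of quadrangulations
of half-perimeter $\ell\ge1$ with $n$ squares satisfies (see \cite{BG,CM})
\begin{equation}\label{count}
8^{-\ell}12^{-n}N(\ell,n)=\frac{\ell\,b_\ell}{(2n+\ell)(n+\ell+1)}\;
2^{-(2n+\ell)}\binom{2n+\ell}{n}.
\end{equation}
Let $W(\ell)$ be the sum of (\ref{count}) over $n$, and let $V(\ell)$ be the same sum
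with an extra factor $n$. Then
\begin{equation}\label{WVI}
W(\ell)=\frac{2b_\ell}{(\ell+1)(\ell+2)},\qquad V(\ell)=\frac{\ell\,b_\ell}{\ell+2},
\qquad\text{and we set}\quad I(\ell)=\ell\,b_\ell .
\end{equation}
These formulas are also used for $\ell=0$. Note that $W$ is decreasing, that $I$ is
increasing, and that for $\ell\ge1$,
$$W(\ell)\asymp\ell^{-5/2},\qquad V(\ell)\asymp\ell^{-1/2},\qquad I(\ell)\asymp\ell^{1/2}.$$

We use three laws on quadrangulations of half-perimeter $\ell$.
\begin{itemize}
\item The \emph{Boltzmann law} $\PP_\ell$ gives $\m$ a probability proportional to
$12^{-|\m|}$.
\item The \emph{pointed law} $\PP^\bullet_\ell$ gives the pair $(\m,x)$, where $x$ is
a square of $\m$, a probability proportional to $12^{-|\m|}$.
\item The law $\PP^\infty_\ell$ is the local limit, as $n\to\infty$, of the uniform
law on maps with $n$ squares. It is carried by one-ended infinite maps \cite{CM,Cu}.
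\end{itemize}
All three are invariant under cyclic renumbering of the sides of the root face. We
associate with them the functions $Z=W$, $Z=V$ and $Z=I$, in this order. The
\emph{target} is $x$ under the second law and infinity under the third. Under
$\PP_\ell$, conditions on the target are void. By (\ref{count}) and (\ref{WVI}), and
because (\ref{count}) is at most $I(\ell)n^{-5/2}$,
\begin{equation}\label{volume}
\EE_\ell|\m|=\frac{V(\ell)}{W(\ell)}=\frac{\ell(\ell+1)}2,\qquad
\PP^\bullet_\ell\bigl[|\m|>n\bigr]\le C\ell\,n^{-1/2}.
\end{equation}

We now recall the spatial Markov property, in the form introduced by Budd \cite{Bu};
see also \cite{Cu}. Suppose that we reveal the root face, $f$ squares, and enough
gluings to connect these faces. The result is a sphere with holes, bounded by the
\emph{free} sides, those whose gluing has not been revealed. Let the holes have
half-perimeters $\ell_1,\dots,\ell_j$. Each map containing this surface is obtained
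exactly once by filling the holes with quadrangulations of these half-perimeters.
Under each of the three laws, the probability that the map contains the surface, with
the target in the first hole, is
\begin{equation}\label{markov}
12^{-f}\,8^{\ell_1+\dots+\ell_j-\ell}\;\frac{Z(\ell_1)}{Z(\ell)}\,W(\ell_2)\cdots W(\ell_j).
\end{equation}
Given this event the fillings are independent. The first has the law associated with
$Z$, and the others are Boltzmann. For the two finite laws this is immediate from the
bijection. For $\PP^\infty_\ell$ it is the standard description of the limit
\cite{Bu,Cu}.

To \emph{peel} a free side is to reveal what it is glued to. In a hole of
half-perimeter $k$, either a new square appears and the half-perimeter becomes $k+1$,
or the side is glued to another side of the hole. The second case requires that an
even number of sides lie between the two. It leaves two holes, of half-perimeters
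$k_1+k_2=k-1$. If the filling is Boltzmann, each such gluing has probability
\begin{equation}\label{glue}
\frac{W(k_1)W(k_2)}{8\,W(k)} .
\end{equation}

\subsection{Walks and their histories}

Consider a walk $X$ that starts in the root face and leaves it through a side $e$. Its
\emph{lifetime} $\zeta$ is the number of steps it spends in squares before it first
returns to the root face. For $1\le t\le\zeta$, the \emph{history} at time $t$ is the
surface made of the squares $X_1,\dots,X_t$, glued only along the edges crossed
between times $1$ and $t$, together with the entrance side and the route taken. There
are finitely many possible histories of each duration.

Attach a history $\pi$ to the root face along $e$. One of the resulting holes is
bounded by the $2\ell-1$ other sides of the root face and by an odd number $2k+1$ of
sides of visited squares. We call it the \emph{root hole}, and we call the other holes
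\emph{pockets}. The number $k=k(\pi)$ and the pockets do not depend on $\ell$ or $e$.
We write $k_t$ for the value of $k$ at time $t$, with $k_0=0$. Then $k_1=1$, and $k_t$
increases by at most $1$ at each step. Put
$$\sigma_p=\min\{t\le\zeta:\ k_t=p\},\qquad \min\emptyset=\infty .$$
In an infinite map, the walk has separated the root face from infinity precisely when
infinity lies in a pocket.

If $\pi$ has duration $t$, contains $f$ squares, and has pockets of half-perimeters
$j_1,j_2,\dots$, define
$$\wt(\pi)=4^{-(t-1)}\,12^{-f}\,8^{k(\pi)}\prod_i8^{j_i}W(j_i).$$

\begin{lemma}[Product formula]\label{product}
Let $\pi_1,\dots,\pi_L$ be histories of durations $t_1,\dots,t_L$, and start $L$ walks
through distinct sides. Consider the event that for every $i$ the $i$th walk has
history $\pi_i$ at time $t_i$, that these histories occupy disjoint sets of squares,
and that the target is in the root hole of each of them. Under each of the three laws,
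its probability is
$$\frac{Z\bigl(\ell+k(\pi_1)+\dots+k(\pi_L)\bigr)}{Z(\ell)}\ \prod_{i=1}^L\wt(\pi_i).$$
Under $\HH$, with no condition on the target, the probability is $\prod_i\wt(\pi_i)$.
\end{lemma}

\begin{proof}
Attach $\pi_1,\dots,\pi_L$ to the root face along the given sides. The holes of this
surface are the pockets of the $\pi_i$ and one further hole, which has
$2\ell-L+\sum_i(2k(\pi_i)+1)$ sides. The event says that the map contains this surface
with the target in the last hole, and that the walks follow the prescribed routes.
The routes have probability $\prod_i4^{-(t_i-1)}$ whatever the fillings are. Now apply
(\ref{markov}).

For the last statement, let $\ell\to\infty$ under $\PP^\infty_\ell$. The event depends
only on a bounded neighborhood of the root edge. We have $I(\ell+k)/I(\ell)\to1$. By
(\ref{markov}), the configurations with infinity in a pocket contribute
$O(W(\ell)/I(\ell))$, which tends to $0$.
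\end{proof}

In particular, $\wt(\pi)$ is the $\HH$-probability of the history $\pi$. We write
$\HH[Y;A]$ for the $\HH$-expectation of $Y$ on the event $A$. For example,
\begin{equation}\label{compare}
\PP_\ell[\zeta\ge t]=\HH\Bigl[\frac{W(\ell+k_t)}{W(\ell)};\ \zeta\ge t\Bigr]\le\HH[\zeta\ge t]=w(t),
\end{equation}
and in the same way $\PP_\ell[\sigma_p<\infty]\le\HH[\sigma_p<\infty]$.

\subsection{Excursions in a fixed map}

Let $\m$ be a finite quadrangulation, and let $\partial$ be the set of sides of its
root face. The \emph{dual network} has the squares and the elements of $\partial$ as
its vertices. It has one edge of unit conductance across each edge of $\m$. Let
$\Pq^y$ be the law of the walk on this network started at $y$ and stopped when it next
reaches $\partial$. The \emph{excursion measure} is
$$\nu=\sum_{e\in\partial}\Pq^e .$$

For a square $x$, let $g_x$ be the voltage when a unit current enters at $x$ and
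$\partial$ is held at $0$. Then $4g_x(y)$ is the expected number of visits to $x$ from
$y$. We have $\en(g_x)=g_x(x)$, the maximum of $g_x$ is at $x$, and $g_x$ changes by at
most $1$ along each edge. The probability $h_x(e)$ that the walk from $x$ stops at
$e\in\partial$ equals the value of $g_x$ at the neighbor of $e$. Summing over $e$ shows
that under $\nu$ the expected number of visits to $x$ is $4$. Hence
\begin{equation}\label{kac}
\nu[\zeta]=4|\m|,\qquad \nu[X\text{ visits }x]=1/g_x(x).
\end{equation}

Let $K$ be a set of squares, with hitting time $T_K$. Reversing the path after its
last visit to $K$ gives
\begin{equation}\label{reverse}
\Pq^x[X\text{ hits }K\text{ and stops at }e]=\Eq^e\bigl[g_x(X_{T_K});\,T_K\le\zeta\bigr].
\end{equation}
Finally, let $A\subset\partial$, and let $f$ equal $0$ on one of the sets $A$, $K$ and
$1$ on the other. Then
\begin{equation}\label{dirichlet}
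\nu[X_0\in A,\ X\text{ hits }K]\le\en(f),
\end{equation}
because the left side is at most the effective conductance between $A$ and $K$.

\section{Survival exponents for one walk}\label{s.one}

\subsection{Statement}

\begin{theorem}\label{one}
For all $p\ge1$ and $t\ge2$,
\begin{gather}
\HH[\sigma_p<\infty]\le C/p,\label{perim}\\
c\,t^{-1/2}(\log t)^{-8}\le w(t)\le C\,t^{-1/2}.\label{time}
\end{gather}
\end{theorem}

In this section we prove the two upper bounds, in three steps. We first show that in
every map the large excursions have bounded total mass. We then compare this with a
second evaluation of the same mass, which gives (\ref{perim}). Lastly we pass from
perimeter to time. The lower bound is proved in Section \ref{s.res}.

\subsection{Large excursions}

Given a square $x$, call an excursion \emph{large} if an independent walk from $x$ hits
one of its squares, before reaching $\partial$, with probability at least $1/4$.

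\begin{lemma}\label{large}
For every finite quadrangulation and every square $x$, the $\nu$-measure of the set of
large excursions is at most $C$.
\end{lemma}

\begin{proof}
Write $g=g_x$ and $h=h_x$. We use the harmonic conjugate of $g$, as in the square
tilings of \cite{BSST,BS}. To each oriented edge of $\m$ assign the value of $g$ on
its left minus the value on its right. The sum around a square is $0$, except around
$x$, where it is $1$. These numbers are therefore the increments of a function
$\theta$ from the vertices of $\m$ to $\mathbb R/\mathbb Z$. Along the root face,
$\theta$ goes once around the circle, and the side $e$ corresponds to an arc $J_e$ of
length $h(e)$. These arcs have disjoint interiors.

Let $\theta(e)$ be the midpoint of $J_e$. For a square $y$, let $\theta(y)$ be the
value of $\theta$ at one of its corners. On the dual network define
$$F=(1-g)_+\,e^{2\pi i\theta}.$$
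We claim that
\begin{equation}\label{energyF}
\en(F)\le C .
\end{equation}
Let $a(y)$ be the sum of $|g(y)-g(y')|$ over the at most four edges $yy'$ at $y$. If $y$
and $y'$ are neighbors, then $\theta(y)$ and $\theta(y')$ are within $a(y)$ and $a(y')$
of the value of $\theta$ at an endpoint of the edge of $\m$ between them. So
$$|F(y)-F(y')|\le C\bigl(a(y)+a(y')\bigr).$$
The left side vanishes unless $g(y)<1$ or $g(y')<1$. In that case $g<3$ at both ends of
every edge at $y$ or $y'$. As degrees are at most $4$, it follows that
$$\en(F)\le C\sum_{yy'}\bigl(g(y)-g(y')\bigr)\bigl(g(y)\wedge3-g(y')\wedge3\bigr)
=C\,\bigl(g(x)\wedge3\bigr).$$
This proves (\ref{energyF}).

Fix $\eta\in(0,1/2)$ and put $\varepsilon=\eta^3$. Say that an excursion from $e_0$ is
\emph{confined} if $|F-F(e_0)|\le\varepsilon$ on the set $K$ of squares that it visits.
Divide the unit circle into at most $C/\varepsilon$ arcs $\Gamma$ of length at most
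$\varepsilon/2$. For each of them apply (\ref{dirichlet}) to the function
$1\wedge\bigl(2\operatorname{dist}(F,\Gamma)/\varepsilon\bigr)$. This shows that the
excursions that are not confined have mass at most $C/\varepsilon^3$.

It remains to show that, for a small absolute $\eta$, no confined excursion is large.
We may assume that $K\ne\emptyset$. Since $|F(e_0)|=1$, we have $g\le\varepsilon$ on
$K$, and in particular $h(e_0)\le\varepsilon$. Let
$$A=\{e\in\partial:\ |F(e)-F(e_0)|>\eta\}.$$
If $e\notin A$, then the midpoint of $J_e$ is within $\eta/4$ of $\theta(e_0)$. If also
$e\ne e_0$, then $\theta(e_0)$ is not interior to $J_e$. So all the arcs $J_e$ with
$e\notin A$ lie within $\eta/2$ of $\theta(e_0)$, and their total length is at most
$\eta$. Now use (\ref{reverse}), and then (\ref{dirichlet}) with the function
$1\wedge\bigl((|F-F(e_0)|-\varepsilon)_+/(\eta-\varepsilon)\bigr)$. We get
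$$\Pq^x[X\text{ hits }K]\le\eta+\varepsilon\,\nu[X_0\in A,\ X\text{ hits }K]
\le\eta+\frac{C\varepsilon}{(\eta-\varepsilon)^2}\le C\eta .$$
This is less than $1/4$ when $\eta$ is small.
\end{proof}

\subsection{The perimeter exponent}

\begin{proof}[Proof of (\ref{perim})]
Sample $(\m,x)$ from $\PP^\bullet_p$, and start a walk through a given side. We
estimate in two ways the probability $q$ that its excursion is large.

Condition first on $(\m,x)$. By invariance under renumbering and Lemma \ref{large},
$$2p\,q=\EE^\bullet_p\bigl[\nu(\text{large excursions})\bigr]\le C .$$

Condition next on the history of the walk. By Lemma \ref{product}, the event that
$\sigma_p<\infty$ and that $x$ is in the root hole at time $\sigma_p$ has probability
$$\HH[\sigma_p<\infty]\;V(2p)/V(p)\ge c\,\HH[\sigma_p<\infty].$$
Given this event and the history, the filling of the root hole has law
$\PP^\bullet_{2p}$. Of the $4p$ sides of this hole, $2p+1$ belong to squares visited by
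the walk. Let $Y$ be the probability, given the filling, that a walk from $x$ first
leaves the filling through one of these $2p+1$ sides. Since $\PP^\bullet_{2p}$ is
invariant under renumbering, the mean of $Y$ is $(2p+1)/(4p)\ge1/2$. As $Y\le1$, we have
$Y\ge1/4$ with probability at least $1/3$, and then the excursion is large. Therefore
$q\ge c\,\HH[\sigma_p<\infty]$.

Comparing the two estimates gives (\ref{perim}).
\end{proof}

\subsection{From perimeter to time}

By (\ref{volume}), (\ref{kac}) and invariance under renumbering,
\begin{equation}\label{meanlife}
\EE_\ell[\zeta]=\frac{4\,\EE_\ell|\m|}{2\ell}=\ell+1 .
\end{equation}

\begin{lemma}\label{duration}
For all integers $r\ge1$ and $t\ge1$,
\begin{gather}
\sum_{s\ge1}\HH[\zeta\ge s,\ k_s\le r]\le Cr,\label{occupation}\\
w(t)\le C\,t^{-1/2},\qquad \HH\bigl[(1+k_t)^{1/2};\ \zeta\ge t\bigr]\le C\,t^{-1/4}.\label{moments}
\end{gather}
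\end{lemma}

\begin{proof}
Take $\ell=r$ in the identity in (\ref{compare}) and sum over time. Since
$W(r+k)\ge c\,W(r)$ for $k\le r$, (\ref{meanlife}) gives (\ref{occupation}).

Let $k_t^*=\max_{s\le t}k_s$. The probability $\HH[\zeta\ge t,\ k^*_t\le r]$ is
nonincreasing in $t$, so by (\ref{occupation}) it is at most $Cr/t$. Together with
(\ref{perim}), this gives
$$\HH[\zeta\ge t,\ r\le k_t^*<2r]\le C\min\{1/r,\ r/t\}.$$
Sum over $r=1,2,4,\dots$, first as it stands and then with the factor $r^{1/2}$. This
yields the two bounds in (\ref{moments}).
\end{proof}

\section{Properties of Boltzmann quadrangulations}\label{s.res}

To bound $w(t)$ from below we must show that excursions visit many squares. By
(\ref{kac}), this amounts to an upper bound on $g_x(x)$ for a typical square $x$. We
shall prove the following.

\begin{proposition}\label{green}
There is a constant $K$ such that for all large $\ell$,
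$$\PP^\bullet_\ell\bigl[g_x(x)\le K(\log\ell)^4\bigr]\ge3/4 .$$
\end{proposition}

A polylogarithmic resistance bound for the uniform infinite triangulation was obtained
in \cite{GM} by a different method. Here it is a consequence of (\ref{perim}).

\subsection{The exit point}

Let $J\in\{0,\dots,\ell\}$ be the cyclic distance between the sides of the root face
through which the walk leaves and returns.

\begin{lemma}\label{exit}
For all $\ell\ge1$ and $j\ge1$, we have $\PP_\ell[J\ge j]\le C/j$.
\end{lemma}

\begin{proof}
We may assume that $2\le j\le\ell$. Call a step \emph{fresh} if it crosses a free side
of the root hole. The first step is fresh, and so is the last one unless $J=0$. Given
the past, the filling of the root hole just before a fresh step has law $\PP_{\ell+k}$,
where $k$ is the current value of $k_t$. So (\ref{glue}) applies, and we make two
observations.

First, a fresh step ends the walk at a given side at distance $i\ge2$ with probability
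at most $Ci^{-5/2}$. Indeed, each of the two holes created by this gluing has at least
$i-1$ sides, and the larger one has half-perimeter at least $(\ell+k-1)/2$.

Second, if $1\le r<\ell$ and $k<2r$, then a fresh step ends the walk with probability at
least $cr^{-3/2}$. To see this, consider the $2r$ sides of the root face that follow the
entrance side. Exactly $r$ of them have the parity needed for a gluing. Each such gluing
creates a hole of half-perimeter at most $3r$. Since $W$ is decreasing, it has
probability at least $W(3r)/8$.

Let $M$ be the number of fresh steps made from times $t<\sigma_j$. By the second
observation, given that $\sigma_r<\infty$, the expected number of fresh steps between
$\sigma_r$ and $\sigma_{2r}$ is at most $Cr^{3/2}$. Summing over the powers of two
$r<j$ and using (\ref{perim}), we get
$$\EE_\ell[M]\le1+\sum_r\frac Cr\,r^{3/2}\le Cj^{1/2}.$$
By the first observation,
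$$\PP_\ell[J\ge j]\le\PP_\ell[\sigma_j<\infty]+\EE_\ell[M]\sum_{i\ge j}Ci^{-5/2}\le C/j .\qedhere$$
\end{proof}

\subsection{Resistances}

Let $R(u,v)$ denote the effective resistance between two vertices of the
quadrangulation itself, with unit conductances on its edges. Recall that $R$ satisfies
the triangle inequality.

\begin{lemma}\label{boundaryR}
Let $u$ and $v$ be the vertices at two given corners of the root face. Then
$\EE_\ell[R(u,v)]\le C\log(\ell+1)$.
\end{lemma}

\begin{proof}
We may assume that the corners are distinct. They divide $\partial$ into two arcs $A$
and $A'$. Let $f$ be the function on the dual network that is $0$ on $A$, $1$ on $A'$,
and harmonic on the squares. Then $\en(f)$ is the $\nu$-measure of the excursions from
$A$ to $A'$.

Along each oriented edge of $\m$, send a flow equal to the value of $f$ on its left
minus the value on its right. Around a vertex these differences telescope, except at
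the two given corners. So if $u\ne v$ this is a unit flow between $u$ and $v$, and in
any case $R(u,v)\le\en(f)$. For each $j$, at most two sides in $A$ are at distance $j$
from $A'$. Lemma \ref{exit} gives
$$\EE_\ell[\en(f)]\le2\sum_{j=1}^{\ell}\PP_\ell[J\ge j]\le C\log(\ell+1).\qedhere$$
\end{proof}

\begin{lemma}\label{bulkR}
Let $v_0$ be the vertex at a given corner of the root face. There is a constant $K$ such
that, for all large $\ell$, with $\PP^\bullet_\ell$-probability at least $9/10$ some
vertex $v_1$ of $x$ satisfies $R(v_0,v_1)\le K(\log\ell)^2$.
\end{lemma}

\begin{proof}
We peel the map, always in the hole that contains $x$, until $x$ is revealed. On this
hole we keep a \emph{reference corner}, initially the given one. If the hole has
half-perimeter $k$, list its sides as $s_1,\dots,s_{2k}$, starting from the reference
corner, and peel $s_k$.

The reference corner is kept unless a gluing puts it and $x$ in different holes. We
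call such a step a \emph{switch}. The edge created by a switch has one endpoint on each
of the two new holes, and the endpoint on the hole of $x$ becomes the new reference
corner. At a switch, the sides of the hole of $x$ are taken from
$s_1,\dots,s_{k-1}$ only or from $s_{k+1},\dots,s_{2k}$ only. So its half-perimeter is
at most $k/2$.

Let us bound the number of switches. Put $\kappa(k,k+1)=2/3$ and
$\kappa(k,k')=W(k-1-k')/4$ for $1\le k'<k$. By (\ref{markov}), the probability that
one step takes the half-perimeter from $k$ to $k'$ without revealing $x$ is
$\kappa(k,k')V(k')/V(k)$. The corresponding probabilities under $\PP^\infty_k$ are
$\kappa(k,k')I(k')/I(k)$, and these sum to $1$. Now $I(k)/V(k)=k+2$. So if we set
$M_n=k+3$, where $k$ is the half-perimeter after $n$ steps, and $M_n=1$ once $x$ has been
revealed, then $(M_n)$ is a martingale.

Write $M_{n+1}/M_n=1+\xi$. At a switch, $\xi\le-1/8$. Hence
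$$\log M_{n+1}-\log M_n\le\xi-c\,\mathbf 1_{\{\text{switch}\}} .$$
Since $\xi$ has conditional mean $0$ and $M_n\ge1$, the expected number of switches is at
most $C\log(\ell+3)$. By the maximal inequality, the event $B$ that the half-perimeter
never exceeds $\ell^2$ has probability at least $1-C/\ell$.

At a switch, the old reference corner and one endpoint of the new edge lie on the
discarded hole. Given the exploration so far, the filling of this hole is Boltzmann.
Resistances in $\m$ are at most those in the filling. So by Lemma \ref{boundaryR}, as
long as the half-perimeter has not exceeded $\ell^2$, the resistance between the old and
the new reference corner has conditional mean at most $1+C\log\ell$. When $x$ is finally
revealed, the reference corner and a corner $v_1$ of $x$ lie on the remaining hole, whose
filling is Boltzmann, and the same bound applies. The triangle inequality gives
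$$\EE^\bullet_\ell[R(v_0,v_1);\,B]\le C(\log\ell)^2,$$
and Markov's inequality completes the proof.
\end{proof}

\subsection{Degrees}

To return from $\m$ to its dual we need a bound on the maximal vertex degree $D$ of $\m$.
Estimates of this kind are standard \cite{AS,BC}. We include a proof for our ensemble.

\begin{lemma}\label{degree}
There is a constant $K$ such that $\PP^\bullet_\ell[D>K\log\ell]\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $\ell\ge2$. Consider either a given corner of the root face under $\PP_\ell$, or a
corner of $x$ under $\PP^\bullet_\ell$. We claim that in both cases the vertex at this
corner has degree greater than $d$ with probability at most
$(11/12)^{\lfloor d/2\rfloor}$.

Start from the face containing the corner and turn around the vertex, peeling one side
at a time. In the second case the root face is initially hidden, and we reveal at each
step which hole contains it. A bipartite map has no loops, so no edge is met twice, and
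the degree is the number of steps. At each stage, the side $s$ to be peeled and the side
$s'$ at which the turn will end are consecutive on a hole, of half-perimeter $k$ say. The
turn ends when $s$ is glued to $s'$. Given the past, a filling of this hole has
probability proportional to $12^{-\#\text{squares}}$, among all fillings or among those
that contain the hidden face.

Suppose that $k\ge2$. The fillings in which $s$ is glued to $s'$ correspond to the
fillings of a hole of half-perimeter $k-1$. Attaching a square along three prescribed
consecutive boundary sides maps \emph{all} fillings of half-perimeter $k$ injectively to
fillings of half-perimeter $k-1$, and divides the weight by $12$. So the turn ends with
probability at least $1/12$. If $k=1$, then either the turn ends, or a new face appears
and $k\ge2$ at the next step. This proves the claim.

Summing over corners and using (\ref{volume}), we get
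$\PP_\ell[D>d]\le C\ell^2(11/12)^{d/2}$. Finally,
$$\PP^\bullet_\ell[D>d]\le\PP^\bullet_\ell\bigl[|\m|>\ell^4\bigr]+\ell^4\,\PP_\ell[D>d]
\le C/\ell+C\ell^6(11/12)^{d/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
View $g=g_x$ as a function on the faces of $\m$, equal to $0$ on the root face. For a
vertex $v$, let $\hat g(v)$ be the maximum of $g$ over the faces at $v$, and let $o(v)$ be
its oscillation over these faces. Then $o(v)\le D$, and the Cauchy--Schwarz inequality
gives $\sum_vo(v)^2\le2D\,\en(g)$. Adjacent vertices $u,v$ share a face, so
$|\hat g(u)-\hat g(v)|\le\max\{o(u),o(v)\}$. The energy of $\hat g$ on $\m$ is therefore at
most $2D^2\en(g)=2D^2g(x)$.

With $v_0$ and $v_1$ as in Lemma \ref{bulkR}, we have $\hat g(v_0)\le D$ and
$\hat g(v_1)=g(x)$. By Dirichlet's principle,
$$\bigl(g(x)-D\bigr)_+^2\le2D^2g(x)\,R(v_0,v_1).$$
Hence $g(x)\le2D+8D^2R(v_0,v_1)$. Now apply Lemmas \ref{bulkR} and \ref{degree}.
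\end{proof}

\subsection{The lower bound for one walk}

\begin{proof}[End of the proof of Theorem \ref{one}]
By Proposition \ref{green} and (\ref{volume}), there is an integer $K$ such that for all
large $\ell$, with $\PP^\bullet_\ell$-probability at least $1/2$, both
$g_x(x)\le K(\log\ell)^4$ and $|\m|\le K\ell^2$. An excursion visits at most
$\zeta\wedge|\m|$ squares. So by (\ref{kac}),
\begin{align*}
2\ell\,\EE_\ell\bigl[\zeta\wedge K\ell^2\bigr]
&\ge\EE_\ell\Bigl[\sum_x\frac1{g_x(x)};\ |\m|\le K\ell^2\Bigr]\\
&=\EE_\ell|\m|\cdot\EE^\bullet_\ell\Bigl[\frac1{g_x(x)};\ |\m|\le K\ell^2\Bigr]
\ge\frac{c\,\ell^2}{(\log\ell)^4}.
\end{align*}
On the other hand, by (\ref{compare}), (\ref{moments}) and the monotonicity of $w$, for
every $t\ge1$,
$$\EE_\ell\bigl[\zeta\wedge K\ell^2\bigr]\le\sum_{s\le K\ell^2}w(s)\le C\sqrt t+K\ell^2w(t).$$
Thus
$$K\ell^2w(t)\ge c\,\ell(\log\ell)^{-4}-C\sqrt t .$$
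Take $\ell=\lceil K'\sqrt t\,(\log t)^4\rceil$ with $K'$ a large constant. For large $t$,
the first term on the right is at least twice the second, and so
$$w(t)\ge\frac c{\ell(\log\ell)^4}\ge c\,t^{-1/2}(\log t)^{-8}.$$
Since $w(t)>0$ for every $t$, the bound holds for all $t\ge2$ after decreasing $c$.
\end{proof}

\section{The intersection exponents}\label{s.proof}

\subsection{The half-plane}

\begin{proof}[Proof of Theorem \ref{main2}]
Sum the last formula of Lemma \ref{product} over all $L$-tuples of histories of duration
$t$. This gives $\HH[\NN_t]=w(t)^L$. The bounds on $w(t)$ are (\ref{time}).
\end{proof}

\subsection{The plane}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\NN_t^*$ be the part of $\NN_t$ on which no walk has separated the root face from
infinity by time $t$. For $L=1$ this is the event in the theorem. It decreases with $t$.
By Lemma \ref{product},
\begin{equation}\label{plane}
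\PP^\infty_\ell[\NN^*_t]=\sum_{\pi_1,\dots,\pi_L}
\frac{I\bigl(\ell+k(\pi_1)+\dots+k(\pi_L)\bigr)}{I(\ell)}\prod_{i=1}^L\wt(\pi_i),
\end{equation}
where the sum is over histories of duration $t$.

\medskip\noindent\emph{Lower bound.}
This probability is positive, so we may assume that $t$ is large. Let
$r=\lfloor c_0t^{1/2}(\log t)^{-8}\rfloor$. If $c_0$ is small enough, then
(\ref{occupation}) and (\ref{time}) give
$$\sum_{s=t+1}^{2t}\HH[\zeta\ge s,\ k_s>r]\ge t\,w(2t)-Cr\ge t\,w(2t)/2 .$$
So there is an $s\in(t,2t]$ such that
\begin{equation}\label{wide}
\HH[\zeta\ge s,\ k_s>r]\ge w(2t)/2 .
\end{equation}
Apply (\ref{plane}) at time $s$ and keep only the terms with $k(\pi_1)>r$. We obtain
$$\PP^\infty_\ell[\NN^*_t]\ge\PP^\infty_\ell[\NN^*_s]\ge c\,r^{1/2}w(2t)^L
\ge c\,t^{1/4-L/2}(\log t)^{-8L-4}.$$

\medskip\noindent\emph{Upper bound.}
The ratio in (\ref{plane}) is at most $C\sum_i(1+k(\pi_i))^{1/2}$. By (\ref{moments}),
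$$\PP^\infty_\ell[\NN^*_t]\le C\,t^{-1/4}\,t^{-(L-1)/2}=C\,t^{-(2L-1)/4}.$$
This settles the case $L=1$. For $L\ge2$ we must also bound the probability of
$\NN_t\setminus\NN_t^*$. It suffices to treat the case where the first walk separates
the root face from infinity. Let $\tau$ be the first time, within its lifetime, at which
it does so, and put $\tau=\infty$ if there is none.

The step at time $\tau$ splits the root hole, so it decreases $k$. By Lemma
\ref{product} and (\ref{perim}), for $p\ge1$,
\begin{equation}\label{tail}
\PP^\infty_\ell[\tau<\infty,\ k_\tau\ge p]\le\PP^\infty_\ell[\sigma_p<\tau]
=\HH[\sigma_p<\infty]\,\frac{I(\ell+p)}{I(\ell)}\le Cp^{-1/2}.
\end{equation}
Given the history at time $\tau$, the filling of the root hole has law $\PP_n$ with
$n=\ell+k_\tau$. On $\NN_t\cap\{\tau\le t\}$, the other $L-1$ walks stay inside this
filling and are disjoint up to time $t$. Apply Lemma \ref{product} under $\PP_n$, and
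use that $W$ is decreasing. The conditional probability of this is at most
$$w(t)^{L-2}\,\PP_n[\zeta\ge t]\le w(t)^{L-2}\min\Bigl\{w(t),\ \frac{n+1}t\Bigr\},$$
by (\ref{compare}), (\ref{meanlife}) and Markov's inequality. With (\ref{tail}) and
(\ref{moments}), we conclude that
$$\PP^\infty_\ell\bigl[\NN_t\cap\{\tau\le t\}\bigr]
\le C\,t^{-(L-2)/2}\cdot\frac1t\Bigl(1+\sum_{1\le p\le\sqrt t}p^{-1/2}\Bigr)
\le C\,t^{-(2L-1)/4}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cut}]
A uniform quadrangulation of the sphere is invariant under re-rooting at a uniform
corner, and the walk on its faces is reversible with respect to the uniform measure.
Passing to the local limit, we find that the map seen from $X_s$, with the paths
$(X_{s-i})_{i\le s}$ and $(X_{s+i})_{i\le t-s}$, is a UIPQ with two independent walks
started at the root face. With probability $3/4$ they leave it through different sides.
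Otherwise $s$ is not a cut time. By Theorem \ref{main1} with $\ell=L=2$, the probability
that $s$ is a cut time is therefore at least $c\,t^{-3/4}(\log t)^{-20}$ and at most
$C\min\{s,t-s\}^{-3/4}$. Now sum over $s$.
\end{proof}

\subsection{Remarks}\label{s.remarks}

The exponents can also be read with boundary length as the clock. By (\ref{wide}) and
(\ref{perim}),
$$c\,p^{-1}(\log p)^{-16}\le\HH[\sigma_p<\infty]\le C\,p^{-1},\qquad p\ge2 .$$
Stop each walk at its own time $\sigma_p$. By Lemma \ref{product}, the probability that
all these times are finite and the stopped walks are disjoint is
$p^{-\widetilde\Delta_L+o(1)}$ in the half-plane. In the plane, if we also ask that no
walk separate the root face from infinity, it is $p^{-2\Delta_L+o(1)}$.

We have not tried to optimize the powers of the logarithm, and we do not know whether
they are needed. The proof of Lemma \ref{product} also applies when a packet of walks is
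sent through each side and only walks from different packets must avoid each other. So
in the half-plane the probabilities for packets multiply exactly. We do not compute the
exponent of a single packet of $n\ge2$ walks.

\end{document}
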